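\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\usepackage[letterpaper,left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ET}{E_{\infty T}}
\newcommand{\isof}{{\cong_{\mathrm{fin}}}}
\newcommand{\qisof}{{\sim_{\mathrm{fin}}}}

\title[A Solid Ergodicity Theorem for Groups of Finite Rank]{A Solid Ergodicity Theorem for Torsion-Free Abelian Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

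\begin{document}

\begin{abstract}
The classification problem for torsion-free abelian groups of finite rank is not treeable, by work of Hjorth and Kechris, and is not universal among countable Borel equivalence relations, by work of Thomas. In this paper, we prove that even the universal treeable relation is not Borel reducible to it, whether the groups are taken up to isomorphism or up to quasi-isomorphism. More precisely, we show that every subrelation of a Bernoulli shift of a countable group splits into a hyperfinite part and countably many parts on which every invariant with values in groups of finite rank is almost everywhere constant. In rank one, this is the solid ergodicity theorem of Chifan and Ioana. The proof uses neither superrigidity nor operator algebras. It applies to any equivalence relation which has a system of truncations of a certain kind, which we call a bounded tower.
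\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Borel reducibility gives a precise meaning to the statement that one classification problem is harder than another. Suppose that $E$ and $F$ are Borel equivalence relations on standard Borel spaces. A \textit{homomorphism} from $E$ to $F$ is a Borel map which sends equivalent points to equivalent points, and it is a \textit{reduction} if it also sends inequivalent points to inequivalent points. A homomorphism is therefore an invariant for $E$ whose values are $F$-classes, and a reduction is a complete invariant.

One of the main test cases for this theory has been the classification of torsion-free abelian groups of finite rank. Our aim is to determine what such groups can encode when they are used as invariants for a Bernoulli shift, or for any of its subrelations. As a consequence, we decide how their classification compares with the universal treeable equivalence relation.

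\subsection*{The Classification Problem for Groups of Finite Rank}

We write $\cong_n$ for the isomorphism relation on torsion-free abelian groups of rank $n$, and $\isof$ for the disjoint union of these relations. Two groups are \textit{quasi-isomorphic} if they have isomorphic subgroups of finite index, and we write $\qisof$ for this coarser relation.

In 1937, Baer \cite{baer} classified the groups of rank one. In modern terms, $\cong_1$ has the same complexity as the relation $E_0$ of eventual agreement of binary sequences. Hjorth and Kechris \cite{hk} conjectured that, for $n\geq 2$, the relation $\cong_n$ is universal, i.e.\ that every countable Borel equivalence relation is reducible to it. Hjorth \cite{hjorth99} showed that $\cong_2$ is strictly harder than $\cong_1$, but Thomas \cite{thomas03} disproved the conjecture by showing that the complexity increases strictly with the rank. Using Popa's superrigidity theorem, he later showed that $\isof$ is not universal either \cite{thomas09}. We refer to \cite{thomas06} for a survey, and to Coskey \cite{coskey} for a comparison of isomorphism with quasi-isomorphism.

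\subsection*{Treeable Equivalence Relations}

A countable Borel equivalence relation is \textit{treeable} if its classes are the components of an acyclic Borel graph. Jackson, Kechris, and Louveau \cite{jkl} showed that there is a universal treeable relation $\ET$, namely the orbit relation of the free group $\mathbb{F}_2$ on the free part of the shift $\{0,1\}^{\mathbb{F}_2}$. For $n\geq 2$, the relation $\cong_n$ is not reducible to $\ET$, by work of Hjorth \cite{hjorth99} and Kechris \cite{kechris00}. This leaves the opposite comparison, which is the treeable form of the conjecture of Hjorth and Kechris:
\begin{center}
\textit{Is $\ET$ reducible to $\cong_n$ for some $n$, or at least to $\isof$?}
\end{center}
The cocycle superrigidity theorems behind the results of Thomas fail for free groups and, as far as we know, this question has remained open.

There are two closely related results. Hjorth \cite{hjorth05} proved that $\ET$ is not reducible to the orbit relation of any \textit{modular} action, i.e.\ an action which permutes each member of a separating sequence of countable partitions. This was extended by Epstein and Tsankov \cite{et}, but the natural partitions of the space of groups of rank $n$ are not permuted by $\mathrm{GL}_n(\mathbb{Q})$. Secondly, the rigidity theorem of Ioana for actions on $p$-adic projective lines \cite[Corollary D]{ioana}, which strengthens a theorem of Hjorth and Thomas \cite{ht}, implies that $\ET$ is not reducible to isomorphism of $p$-local groups of rank two.

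We answer the question in every rank, with no restriction on the primes.

\begin{thm}(Corollary \ref{treeablecor})
There is no countable-to-one homomorphism from $\ET$ to $\isof$ or to $\qisof$. In particular, $\ET$ and $\cong_n$ are incomparable under Borel reducibility for every $n\geq 2$.
\end{thm}

\subsection*{Solid Ergodicity and Entropy}

A relation on a measure space is \textit{$F$-ergodic} if every homomorphism from it to $F$ sends a conull set into a single class. By a theorem of Jones and Schmidt \cite{js}, $E_0$-ergodicity is the same as strong ergodicity. The solid ergodicity theorem of Chifan and Ioana can therefore be read as a statement about groups of rank one.

\begin{thm}\cite{ci}\label{citheorem}
Suppose that $\Rel$ is a subequivalence relation of the orbit relation of a Bernoulli shift $\Gamma\curvearrowright(X,\mu)$. Then, $X$ has a countable partition into $\Rel$-invariant sets $X_0,X_1,\dots$ such that $\Rel$ is $\mu$-hyperfinite on $X_0$ and is $\cong_1$-ergodic on $X_i$ for each $i\geq 1$.
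\end{thm}

Their proof uses Popa's deformation/rigidity theory for von Neumann algebras. We will extend the theorem to all finite ranks by means of entropy. The relevant phenomenon is that a process obtained equivariantly from independent variables on a non-amenable group cannot carry much information at a vertex if that information almost determines the values at the neighbouring vertices. On regular trees this is the edge-vertex entropy inequality, which comes from work of Bowen \cite{bowen} and of Backhausz and Szegedy \cite{bs}. Cs\'oka, Harangi, and Vir\'ag \cite{chv} proved inequalities of this kind on more general graphs. We will need a version in which the graph is a random subgraph, itself depending on the independent variables.

\subsection*{An Ergodicity Theorem for Bounded Towers}

In Section \ref{graphsection}, we fix our terminology and recall why a relation which is not hyperfinite contains an expanding subgraph of bounded degree. This material is due to Kaimanovich \cite{kaimanovich} and Dodziuk \cite{dodziuk}, and we prove the forms which we use.

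In Section \ref{driftsection}, we attach to each event $A$ in a Bernoulli shift a vector in a multiple of the regular representation, which we call its \textit{drift}. It records the bias of each coordinate, given $A$, as the coordinates are revealed one at a time. This is a discrete form of the drift of F\"ollmer \cite{follmer}, see also \cite{lehec}. We make it equivariant by revealing the coordinates in a random order, a device which goes back to Kieffer \cite{kieffer}. A small event has a long drift, whereas two events which share a fixed proportion of their mass have nearby drifts on the overlap. This leads to our main estimate.

\begin{thm}(Theorem \ref{labeltheorem})
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a factor of a Bernoulli shift, and that $G$ is a Borel graph on a non-null subset of $X$, with edges given by a finite symmetric set $S\subseteq\Gamma$ and with isoperimetric constant at least $h>0$. Suppose that the vertices have Borel labels in a countable set, and that each label is adjacent to at most $L$ labels. Then, some label occurs on a set of measure at least $(eL)^{-64|S|^2/h^2}$.
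\end{thm}

In Section \ref{towersection}, we introduce \textit{bounded towers}. A bounded tower for a relation $F$ is a separating sequence of truncation maps such that, for points related by an equivalence of given complexity, the truncation of one determines the truncation of the other up to a number of choices which does not depend on the level. Applying the estimate at every level gives the following result.

\begin{thm}(Theorem \ref{solidtheorem})
Suppose that $\Gamma$ is a countable group, that $\Gamma\curvearrowright(X,\mu)$ is a factor of a Bernoulli shift, and that $\Rel$ is a Borel subequivalence relation of its orbit relation. Then, $X$ has a countable partition into $\Rel$-invariant Borel sets $X_0,X_1,\dots$ such that
\begin{enumerate}
\item $\Rel$ is $\mu$-hyperfinite on $X_0$,
\item For each $i\geq 1$, $\Rel$ is $F$-ergodic on $X_i$ for every relation $F$ with a bounded tower.
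\end{enumerate}
\end{thm}

Finally, in Section \ref{groupsection}, we show that the truncations $M\mapsto M\cap\frac{1}{k!}\mathbb{Z}^n$ form a bounded tower for both $\isof$ and $\qisof$. Hence, Theorem \ref{citheorem} remains true with $\cong_1$ replaced by either of these relations.

\subsection*{Applications}

Besides the answer to the question above, we obtain two characterisations. An infinite countable group is non-amenable if and only if its non-trivial Bernoulli shifts are $\isof$-ergodic, see Corollary \ref{amenablecor}. Moreover, a subrelation of a Bernoulli shift can be classified almost everywhere by groups of finite rank if and only if it can be classified almost everywhere by groups of rank one, see Corollary \ref{rankonecor}. Thus, although the relations $\cong_n$ form a strictly increasing chain, no subrelation of a Bernoulli shift distinguishes them once null sets are ignored.

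\section*{Notation}

The following conventions are in force throughout.
\begin{itemize}
\item $\Gamma$ is a countable group with a Borel measure-preserving action on a standard probability space $(X,\mu)$, and $E_\Gamma$ is the orbit relation of this action,
\item Homomorphisms and reductions between equivalence relations are Borel,
\item A countable set may be finite, and all logarithms are natural,
\item The letters $A,C,D$ denote events, and $M,N$ denote torsion-free abelian groups.
\end{itemize}

\section{Equivalence Relations and Expanding Graphs}\label{graphsection}

In this section, we reduce hyperfiniteness to the absence of expanding subgraphs, and we record the analytic inequality which such subgraphs satisfy.

\subsection{Hyperfiniteness}

\begin{defn}
A \textit{subrelation} of $E_\Gamma$ is a Borel equivalence relation $\Rel\subseteq E_\Gamma$ on a Borel subset $X'$ of $X$. We say that $\Rel$ is
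\begin{enumerate}
\item \textit{$\mu$-hyperfinite} if, on a conull Borel subset of $X'$, it is the union of an increasing sequence of Borel equivalence relations with finite classes,
\item \textit{$F$-ergodic}, for a Borel equivalence relation $F$, if every homomorphism from $\Rel$ to $F$ sends a conull subset of $X'$ into one $F$-class.
\end{enumerate}
\end{defn}

Every null set is contained in a $\Gamma$-invariant Borel null set, so the sets which we discard may always be taken to be invariant. The following standard results are needed only for the corollaries in Section \ref{consequences}.

\begin{prop}\label{standardfacts}
\begin{enumerate}
\item\label{factamenable} \cite{jkl,ow} If the action of $\Gamma$ is essentially free, then $E_\Gamma$ is $\mu$-hyperfinite if and only if $\Gamma$ is amenable,
\item\label{factrankone} \cite{baer,djk} The union of an increasing sequence of Borel equivalence relations with finite classes is reducible to $E_0$, and $E_0$ is reducible to $\cong_1$,
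\item\label{facttreeable} \cite{hjorth99,kechris00,jkl} For $n\geq 2$, the relation $\cong_n$ is not treeable, and hence is not reducible to $\ET$.
\end{enumerate}
\end{prop}

\subsection{Expanding Subgraphs}

\begin{defn}
Suppose that $S\subseteq\Gamma$ is finite and symmetric, and that $U\subseteq X$ is Borel.
\begin{enumerate}
\item An \textit{$S$-graph} on $U$ is a symmetric irreflexive Borel relation $G\subseteq U\times U$, all of whose pairs have the form $(x,sx)$ with $s\in S$. We write $U_s:=\{x\in U:(x,sx)\in G\}$,
\item For $h>0$, we say that $G$ is \textit{$h$-expanding} if $\mu(U)>0$ and, for every finite $K\subseteq U$, at least $h|K|$ edges join $K$ to $U\setminus K$.
\end{enumerate}
\end{defn}

We note that every vertex of an $S$-graph has degree at most $|S|$.

\begin{lem}\cite[cf.]{kaimanovich}\label{exhaustion}
Suppose that $G$ is an $S$-graph on $X'$, and that no restriction of $G$ to a Borel subset of $X'$ is $h$-expanding. Then, there is a Borel equivalence relation $\mathcal{Q}$ on $X'$, with finite $G$-connected classes, such that the set of points having a neighbour outside their own class has measure at most $(1+|S|)h$.
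\end{lem}

\begin{proof}
Suppose that $U\subseteq X'$ is Borel and non-null. Call a finite set $K\subseteq U$ \textit{thin in $U$} if it is connected and fewer than $h|K|$ edges join $K$ to $U\setminus K$. Any finite set which violates the expansion inequality for $G|_U$ has a thin connected component. Every thin set has the form $Px$, for some finite $P\subseteq\Gamma$ and $x\in X$. Let $Z_P$ be the Borel set of those $x$ for which $Px$ is thin in $U$.

If every $Z_P$ were null, then removing the $\Gamma$-saturation of their union from $U$ would leave an $h$-expanding graph. Hence, some $Z_P$ is non-null. The Borel graph which joins distinct points $x,x'\in Z_P$ when $Px\cap Px'\neq\emptyset$ has bounded degree, and so it has a finite Borel colouring \cite{kst}. If $Z$ is a non-null colour class, then $PZ$ is a non-null Borel subset of $U$ with a Borel partition into thin sets.

We now exhaust $X'$ by transfinite recursion. As long as $U^\alpha:=X'\setminus\bigcup_{\alpha'<\alpha}W^{\alpha'}$ is non-null, choose a non-null Borel set $W^\alpha\subseteq U^\alpha$ with a Borel partition into sets which are thin in $U^\alpha$. The process stops at a countable ordinal. Let the classes of $\mathcal{Q}$ be all the chosen thin sets, together with the singletons of the remaining null set.

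For $x\in W^\alpha$, let $b(x)$ be the number of neighbours of $x$ which lie in $U^\alpha$ but outside the class of $x$. The average of $b$ over each class is less than $h$. Since $\mathcal{Q}\subseteq E_\Gamma$ preserves $\mu$, we have $\int b\,d\mu\leq h$, and so $W:=\{b>0\}$ has measure at most $h$. If $x\in W^\alpha$ and $y\in W^{\alpha'}$ are neighbours in different classes and $\alpha\leq\alpha'$, then $y\in U^\alpha$. Therefore, $x\in W$ and $y\in SW$, which gives the result.
\end{proof}

\begin{prop}\label{expandingsubgraph}
Suppose that $\Rel$ is a subrelation on $X'$ which is not $\mu$-hyperfinite. Suppose that $G_1\subseteq G_2\subseteq\cdots$, where each $G_d$ is an $S_d$-graph on $X'$, and that $\bigcup_dG_d$ is $\Rel$ with the diagonal removed. Then, there exist $d\geq 1$, $h>0$, and a Borel set $U\subseteq X'$ such that $G_d|_U$ is $h$-expanding.
\end{prop}

\begin{proof}
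Suppose not. By Lemma \ref{exhaustion}, for each $d$ there is a Borel equivalence relation $\mathcal{Q}_d\subseteq\Rel$ with finite classes such that the set of points with a $G_d$-neighbour outside their $\mathcal{Q}_d$-class has measure at most $2^{-d}$. By the Borel--Cantelli lemma, almost every point lies in only finitely many of these sets. Hence, on a conull set,
\begin{equation*}
\Rel=\bigcup_{k\geq 1}\bigcap_{d\geq k}\mathcal{Q}_d,
\end{equation*}
and so $\Rel$ is $\mu$-hyperfinite.
\end{proof}

\subsection{The Cheeger Inequality}

The following is the discrete Cheeger inequality \cite{dodziuk}, in a form which allows the action to have stabilisers.

\begin{lem}\label{cheeger}
Suppose that $G$ is an $h$-expanding $S$-graph on $U$, that $x\in X$, and that $u\in\ell^2(\Gamma)$ is a real function with $u(\gamma)=0$ whenever $\gamma x\notin U$. Then,
\begin{equation*}
\frac{h^2}{2|S|}\sum_{\gamma\in\Gamma}u(\gamma)^2\leq\sum_{s\in S}\ \sum_{\gamma\,:\,\gamma x\in U_s}\big(u(s\gamma)-u(\gamma)\big)^2.
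\end{equation*}
\end{lem}

\begin{proof}
For $y\in U$, let $g(y):=\big(\sum_{\gamma x=y}u(\gamma)^2\big)^{1/2}$, so that $\|g\|_2=\|u\|_2$. For $t>0$ the set $\{g^2>t\}$ is finite. Applying the expansion inequality to it and integrating over $t$, we obtain
\begin{equation*}
h\|g\|_2^2\leq\sum_{\{y,y'\}}\big|g(y)^2-g(y')^2\big|\leq\bigg(\sum_{\{y,y'\}}\big(g(y)-g(y')\big)^2\bigg)^{1/2}\big(2|S|\,\|g\|_2^2\big)^{1/2},
\end{equation*}
where the sums are over unordered edges of $G$. The second inequality uses the Cauchy--Schwarz inequality and the bound on the degrees.

For each edge, choose an orientation $(y,y')$ and an element $s\in S$ with $y'=sy$. Then, $y\in U_s$, and $\gamma\mapsto s\gamma$ is a bijection from $\{\gamma:\gamma x=y\}$ to $\{\gamma:\gamma x=y'\}$. By the triangle inequality in $\ell^2$,
\begin{equation*}
\big(g(y)-g(y')\big)^2\leq\sum_{\gamma x=y}\big(u(s\gamma)-u(\gamma)\big)^2.
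\end{equation*}
Distinct edges give distinct pairs $(s,y)$, and the result follows by summing.
\end{proof}

\section{Drifts of Events}\label{driftsection}

In this section, we construct the drift of an event in a Bernoulli shift. We then compare drifts along the edges of an expanding subgraph in order to prove our main estimate.

\subsection{Bernoulli Factors}

Let $I:=\Gamma\times\mathbb{N}$, with $\Gamma$ acting by left translation on the first coordinate. We let $\BB:=\{-1,1\}^I$, with the uniform product measure $\beta$, and $\Omega:=[0,1]^I$, with the product of Lebesgue measures. The group acts on both spaces by $(\gamma x)_i=x_{\gamma^{-1}i}$, and diagonally on $\BB\times\Omega$.

\begin{defn}
The action $\Gamma\curvearrowright(X,\mu)$ is a \textit{Bernoulli factor} if there is a Borel map $\pi:\BB\rightarrow X$, equivariant almost everywhere, such that $\pi_*\beta=\mu$.
\end{defn}

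Every standard probability space $(K,\kappa)$ is the image of $\{-1,1\}^{\mathbb{N}}$ under a measure-preserving map. Hence, every Bernoulli shift $\Gamma\curvearrowright(K^\Gamma,\kappa^\Gamma)$, and every factor of one, is a Bernoulli factor.

We will work in the real Hilbert space $\Hil:=L^2(\BB\times\Omega;\ell^2(I))$, whose norm we denote by $\|\cdot\|$. Each $\gamma\in\Gamma$ defines an isometry $\gamma^*$ of $\Hil$ by
\begin{equation*}
(\gamma^*V)(z)_i:=V(\gamma z)_{\gamma i}.
\end{equation*}
For a Borel set $A\subseteq\BB$, we write $\one_A$ for multiplication by the indicator function of $A\times\Omega$, and we let $\iota(A):=\log(1/\beta(A))$. Expressions such as $\beta(A)\iota(A)$ are taken to be zero when $A$ is null.

\subsection{The Drift of a Cylinder Set}

By a \textit{cylinder set} we mean a subset of $\BB$ which is determined by finitely many coordinates. Almost every $\omega\in\Omega$ has distinct coordinates, and so defines a linear order on $I$.

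\begin{defn}
Suppose that $A$ is a cylinder set determined by the coordinates in a finite set $J\subseteq I$. The \textit{drift} of $A$ is the element $v_A\in\Hil$ which is zero outside $A\times\Omega$ and is given, for $x\in A$, by
\begin{equation*}
v_A(x,\omega)_i:=\mathbb{E}\big[\,y_i\ \big|\ y\in A,\text{ and }y_j=x_j\text{ for all }j\in J\text{ with }\omega_j<\omega_i\,\big],
\end{equation*}
where $y$ is a random point of $\BB$ with law $\beta$.
\end{defn}

Since the coordinates of $y$ are independent and have mean zero, $v_A(x,\omega)_i=0$ for $i\notin J$, and $v_A$ does not change when $J$ is enlarged. In particular, the drift is well defined, and $v_{\BB}=0$.

\begin{lem}\label{driftlemma}
Suppose that $C\subseteq A$ are cylinder sets and that $\gamma\in\Gamma$. Then,
\begin{enumerate}
\item\label{drift1} $\one_Av_A=v_A$ and $\gamma^*v_A=v_{\gamma^{-1}A}$,
\item\label{drift2} $\beta(A)\iota(A)\leq\|v_A\|^2\leq 2\beta(A)\iota(A)$,
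\item\label{drift3} $\|\one_C(v_A-v_C)\|^2\leq 2\beta(C)\log\big(\beta(A)/\beta(C)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (\ref{drift1}) follows from the definition and the invariance of $\beta$. For the others, we may assume that the sets are non-empty and are determined by the same finite set $J$. Let $\beta_C$ and $\beta_A$ be the laws of $(y_j)_{j\in J}$ conditioned on $C$ and on $A$. The relative entropy of $\beta_C$ with respect to $\beta_A$ is $\log(\beta(A)/\beta(C))$.

Fix $\omega$ with distinct coordinates, and order $J$ according to $\omega$. Under $\beta_A$, the conditional law of the $i$-th coordinate, given that the earlier coordinates agree with those of $x$, is the law on $\{-1,1\}$ with mean $v_A(x,\omega)_i$. The same holds for $C$. Therefore, by the chain rule in Lemma \ref{entropyfacts},
\begin{equation}\label{chainequation}
\beta(C)\log\frac{\beta(A)}{\beta(C)}=\int_C\sum_{i\in J}\Delta\big(v_C(x,\omega)_i\,,\,v_A(x,\omega)_i\big)\,d\beta(x),
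\end{equation}
where $\Delta(a,b)$ is the relative entropy of the law with mean $a$ with respect to the law with mean $b$. By the same lemma, $\Delta(a,b)\geq(a-b)^2/2$, and integrating over $\omega$ gives (\ref{drift3}). Applying Equation (\ref{chainequation}) to the pair $A\subseteq\BB$, and using $a^2/2\leq\Delta(a,0)\leq a^2$, gives (\ref{drift2}).
\end{proof}

\subsection{The Drift of a Borel Set}

\begin{prop}\label{driftborel}
The map $A\mapsto v_A$ extends to all Borel subsets of $\BB$, taken modulo null sets, in such a way that the three statements of Lemma \ref{driftlemma} remain true.
\end{prop}

\begin{proof}
Suppose that $C\subseteq A$ are cylinder sets. Let $D:=A\setminus C$ and $\delta:=\beta(D)$. By Lemma \ref{driftlemma} and the inequality $\log(1+t)\leq t$, we have $\|\one_C(v_A-v_C)\|^2\leq 2\delta$. Applying the lemma to $D\subseteq A$, we also have
\begin{equation*}
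\|\one_Dv_A\|\leq\|v_D\|+\|\one_D(v_A-v_D)\|\leq 2\big(2\delta\log(1/\delta)\big)^{1/2}.
\end{equation*}
Since $v_A-v_C$ is the orthogonal sum of $\one_C(v_A-v_C)$ and $\one_Dv_A$, it follows that
\begin{equation*}
\|v_A-v_C\|^2\leq 2\delta+8\delta\log(1/\delta).
\end{equation*}
Comparing two arbitrary cylinder sets with their intersection, we see that $A\mapsto v_A$ is uniformly continuous for the metric $\beta(A\mathbin{\triangle}A')$. Cylinder sets are dense in the measure algebra, and so the map has a unique continuous extension.

Given Borel sets $C\subseteq A$, we can choose cylinder sets $C_k\subseteq A_k$ converging to them. If $V_k\rightarrow V$ in $\Hil$, then $\one_{C_k}V_k\rightarrow\one_CV$, and similarly for $A_k$. Hence, all three statements pass to the limit.
\end{proof}

In order to treat partitions of infinite entropy, we will normalise the drift.

\begin{defn}
If $0<\beta(A)<1$, then the \textit{normalised drift} of $A$ is $w_A:=\iota(A)^{-1/2}v_A$.
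\end{defn}

\begin{cor}\label{normalised}
Suppose that $C\subseteq A$ are Borel sets with $0<\beta(C)\leq\beta(A)<1$. Then, we have $\beta(A)\leq\|w_A\|^2\leq 2\beta(A)$ and
\begin{equation*}
\|\one_C(w_A-w_C)\|^2\leq\frac{8}{\iota(A)}\,\beta(C)\log\frac{\beta(A)}{\beta(C)}.
\end{equation*}
\end{cor}

\begin{proof}
The first statement is immediate from Proposition \ref{driftborel}. For the second, we note that
\begin{equation*}
\iota(A)^{1/2}\,\one_C(w_A-w_C)=\one_C(v_A-v_C)+\big(\iota(C)^{1/2}-\iota(A)^{1/2}\big)w_C.
\end{equation*}
Since $(\sqrt{a}-\sqrt{b})^2\leq a-b$ for $a\geq b\geq 0$, each term on the right has squared norm at most $2\beta(C)(\iota(C)-\iota(A))$. The result follows from the triangle inequality.
\end{proof}

\subsection{Labellings of Expanding Subgraphs}

Fix a Bernoulli factor $\pi:\BB\rightarrow X$ and an $h$-expanding $S$-graph $G$ on $U\subseteq X$. We write $\widetilde{U}:=\pi^{-1}(U)$ and $\widetilde{U}_s:=\pi^{-1}(U_s)$.

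\begin{lem}\label{poincare}
Suppose that $V\in\Hil$ satisfies $\one_{\widetilde{U}}V=V$. Then,
\begin{equation*}
\frac{h^2}{2|S|}\|V\|^2\leq\sum_{s\in S}\big\|\one_{\widetilde{U}_s}(s^*V-V)\big\|^2.
\end{equation*}
\end{lem}

\begin{proof}
For $z=(x,\omega)\in\BB\times\Omega$ and $k\in\mathbb{N}$, define a function on $\Gamma$ by $u_{z,k}(\gamma):=V(\gamma z)_{(\gamma,k)}$. We note that $u_{z,k}(s\gamma)=(s^*V)(\gamma z)_{(\gamma,k)}$. Since each $\gamma$ preserves the measure on $\BB\times\Omega$, we have
\begin{align*}
\int\sum_k\sum_{\gamma}u_{z,k}(\gamma)^2\,dz&=\|V\|^2,\\
\int\sum_k\ \sum_{\gamma\,:\,\gamma\pi(x)\in U_s}\big(u_{z,k}(s\gamma)-u_{z,k}(\gamma)\big)^2\,dz&=\big\|\one_{\widetilde{U}_s}(s^*V-V)\big\|^2.
\end{align*}
In particular, for almost every $z$, each $u_{z,k}$ lies in $\ell^2(\Gamma)$. Moreover, it vanishes at $\gamma$ unless $\gamma\pi(x)\in U$. We apply Lemma \ref{cheeger} at the point $\pi(x)$, sum over $k$, and integrate over $z$.
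\end{proof}

\begin{defn}
A \textit{labelling} of $G$ is a Borel map $\varphi$ from $U$ to a countable set. It has \textit{ambiguity at most $L$}, where $L\geq 1$, if for every label $a$ the set
\begin{equation*}
\{\varphi(y):(x,y)\in G\text{ for some }x\text{ with }\varphi(x)=a\}
\end{equation*}
has at most $L$ elements.
\end{defn}

\begin{thm}\label{labeltheorem}
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a Bernoulli factor, that $G$ is an $h$-expanding $S$-graph on $U\subseteq X$, and that $\varphi$ is a labelling of $G$ with ambiguity at most $L$. Then, there is a label $a$ such that
\begin{equation*}
\mu\big(\varphi^{-1}(a)\big)\geq(eL)^{-64|S|^2/h^2}.
\end{equation*}
\end{thm}

\begin{proof}
Let $A_a:=\pi^{-1}(\varphi^{-1}(a))$, and consider only the labels for which this set is non-null. Let $\iota_0:=\min_a\iota(A_a)$. If $\iota_0=0$, then there is nothing to prove, so suppose that $\iota_0>0$. The sets $A_a$ partition $\widetilde{U}$ up to a null set. Hence, by Corollary \ref{normalised}, the orthogonal sum
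\begin{equation*}
V:=\sum_aw_{A_a}
\end{equation*}
converges in $\Hil$, and satisfies $\one_{\widetilde{U}}V=V$ and $\|V\|^2\geq\mu(U)$.

Fix $s\in S$. Up to a null set, $\widetilde{U}_s$ is partitioned by the sets
\begin{equation*}
C_{ab}:=\widetilde{U}_s\cap A_a\cap s^{-1}A_b.
\end{equation*}
On $C_{ab}\times\Omega$ we have $V=w_{A_a}$ and, by equivariance of the drift, $s^*V=w_{s^{-1}A_b}$. If $C_{ab}$ is non-null, then we can compare both of these with $w_{C_{ab}}$ using Corollary \ref{normalised}. Since $\beta(s^{-1}A_b)=\beta(A_b)$, this gives
\begin{equation*}
\big\|\one_{C_{ab}}(s^*V-V)\big\|^2\leq\frac{16}{\iota_0}\,\beta(C_{ab})\bigg(\log\frac{\beta(A_a)}{\beta(C_{ab})}+\log\frac{\beta(A_b)}{\beta(C_{ab})}\bigg).
\end{equation*}

For fixed $a$, at most $L$ of the sets $C_{ab}$ are non-null, and their total measure is at most $\beta(A_a)$. Since $G$ is symmetric, for fixed $b$ at most $L$ of them are non-null, and their total measure is at most $\beta(A_b)$. We sum the first logarithmic term over $b$ and then $a$, and the second over $a$ and then $b$. By Lemma \ref{sumlemma}, we obtain
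\begin{equation*}
\big\|\one_{\widetilde{U}_s}(s^*V-V)\big\|^2\leq\frac{32}{\iota_0}(1+\log L)\,\mu(U).
\end{equation*}
Therefore, by Lemma \ref{poincare},
\begin{equation*}
\frac{h^2}{2|S|}\,\mu(U)\leq\frac{32|S|}{\iota_0}(1+\log L)\,\mu(U).
\end{equation*}
As $\mu(U)>0$, it follows that $\iota_0\leq 64|S|^2h^{-2}\log(eL)$, as required.
\end{proof}

\begin{remark}
A polynomial dependence on $L$ cannot be avoided. Indeed, independent uniform labels from an alphabet with $L$ letters have ambiguity at most $L$, and each occurs with probability $1/L$. What matters below is that the bound does not involve the number of labels, or the number of coordinates needed to approximate $G$ and $\varphi$.
\end{remark}

\section{Bounded Towers}\label{towersection}

We now describe the equivalence relations to which Theorem \ref{labeltheorem} can be applied, and prove the ergodicity theorem for them.

\subsection{Towers of Truncations}

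\begin{defn}\label{towerdefn}
Suppose that $F$ is a Borel equivalence relation on a standard Borel space $Y$. A \textit{bounded tower} for $F$ consists of Borel maps $\tau_k:Y\rightarrow Y_k$ to countable sets, for $k\geq 1$, together with symmetric Borel relations $F_1\subseteq F_2\subseteq\cdots$ with union $F$, such that
\begin{enumerate}
\item\label{tower1} Each $\tau_k$ factors through $\tau_{k+1}$,
\item\label{tower2} The maps $\tau_k$ jointly separate the points of $Y$,
\item\label{tower3} For each $d$, there is an integer $L_d\geq 1$ such that, for all $k$ and all $a\in Y_k$, the set
\begin{equation*}
\{\tau_k(y'):(y,y')\in F_d\text{ for some }y\text{ with }\tau_k(y)=a\}
\end{equation*}
has at most $L_d$ elements.
\end{enumerate}
\end{defn}

\begin{lem}\label{towerbasic}
Suppose that $F$ has a bounded tower. Then, every $F$-class is countable, and every Borel equivalence relation $F'\subseteq F$ on $Y$ has a bounded tower.
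\end{lem}

\begin{proof}
Any finite set of points is separated by a single map $\tau_k$. Hence, each point is $F_d$-related to at most $L_d$ points. For the second statement, we use the same maps $\tau_k$ with the relations $F_d\cap F'$.
\end{proof}

\begin{exmp}\label{modularexample}
Suppose that a countable group $\Lambda$ has a modular Borel action on $Y$. By taking common refinements, we may assume that the invariant partitions are nested, and we let $\tau_k$ be the corresponding quotient maps. Write $\Lambda$ as an increasing union of finite symmetric sets $T_d$ containing the identity. The relations $F_d:=\{(y,ty):y\in Y,\ t\in T_d\}$ then define a bounded tower for the orbit relation, with $L_d=|T_d|$. In particular, equality on $\{0,1\}^{\mathbb{N}}$ has a bounded tower.
\end{exmp}

\subsection{The Ergodicity Theorem}

\begin{prop}\label{nullfibres}
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a Bernoulli factor, that $\Rel$ is a subrelation on $X'\subseteq X$, and that $F$ has a bounded tower. If there is a homomorphism $f$ from $\Rel$ to $F$, all of whose fibres are null, then $\Rel$ is $\mu$-hyperfinite.
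\end{prop}

\begin{proof}
Write $\Gamma$ as an increasing union of finite symmetric sets $S_d$, and define
\begin{equation*}
G_d:=\{(x,y)\in\Rel:x\neq y,\ y\in S_dx,\ (f(x),f(y))\in F_d\}.
\end{equation*}
These are $S_d$-graphs which increase to $\Rel$ with the diagonal removed. Suppose that $\Rel$ is not $\mu$-hyperfinite. By Proposition \ref{expandingsubgraph}, there exist $d$, $h>0$, and $U\subseteq X'$ such that $G_d|_U$ is $h$-expanding.

For every $k$, the map $\varphi_k:=\tau_k\circ f|_U$ is a labelling of $G_d|_U$ with ambiguity at most $L_d$. By Theorem \ref{labeltheorem}, it has a fibre of measure at least
\begin{equation*}
\eta:=(eL_d)^{-64|S_d|^2/h^2},
\end{equation*}
which does not depend on $k$. There are at most $1/\eta$ such fibres at each level and, by Condition (\ref{tower1}) of Definition \ref{towerdefn}, each one at level $k+1$ is contained in one at level $k$. By K\"onig's lemma, we can choose one at every level so as to form a decreasing sequence. The intersection has measure at least $\eta$, and $f$ is constant on it by Condition (\ref{tower2}). This contradicts our assumption on the fibres of $f$.
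\end{proof}

\begin{thm}\label{solidtheorem}
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a Bernoulli factor and that $\Rel$ is a subrelation on $X'\subseteq X$. Then, $X'$ has a countable partition into $\Rel$-invariant Borel sets $X_0,X_1,\dots$, with $X_0$ possibly empty, such that
\begin{enumerate}
\item $\Rel|_{X_0}$ is $\mu$-hyperfinite,
\item For each $i\geq 1$, the set $X_i$ is non-null, and $\Rel|_{X_i}$ is $F$-ergodic for every Borel equivalence relation $F$ with a bounded tower.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a sequence of $\Rel$-invariant Borel sets which is dense, in the measure algebra, among all such sets. Their indicator functions define an invariant Borel map $\rho:X'\rightarrow\{0,1\}^{\mathbb{N}}$. Every invariant Borel set agrees, up to a null set, with the preimage of a Borel set under $\rho$. Hence, $\Rel$ is ergodic on each non-null fibre of $\rho$.

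Let $X_1,X_2,\dots$ be the non-null fibres on which $\Rel$ is not $\mu$-hyperfinite, and let $X_0$ be the complement of their union. The union of the null fibres of $\rho$ is Borel, and $\Rel$ is $\mu$-hyperfinite on it by Proposition \ref{nullfibres} and Example \ref{modularexample}. Therefore, $X_0$ is a countable disjoint union of invariant sets on which $\Rel$ is $\mu$-hyperfinite, and the first statement follows.

Now, suppose that $i\geq 1$, that $F$ has a bounded tower, and that $f$ is a homomorphism from $\Rel|_{X_i}$ to $F$. By Proposition \ref{nullfibres}, some fibre $f^{-1}(y)$ is non-null. The preimage of the $F$-class of $y$ is then a non-null invariant Borel set, and so it is conull in $X_i$ by ergodicity.
\end{proof}

\section{Torsion-Free Abelian Groups of Finite Rank}\label{groupsection}

In this section, we construct a bounded tower for groups of finite rank and deduce the results stated in the Introduction.

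\subsection{Truncations of Subgroups}

Following \cite{thomas03}, let $R(n)\subseteq\{0,1\}^{\mathbb{Q}^n}$ be the standard Borel space of subgroups of $\mathbb{Q}^n$ which contain a basis, and let $R:=\coprod_{n\geq 1}R(n)$. Every torsion-free abelian group of rank $n$ is isomorphic to a member of $R(n)$. Isomorphic or quasi-isomorphic groups have the same rank. For $M,N\in R(n)$, we recall that
\begin{itemize}
\item $M$ and $N$ are isomorphic if and only if $tM=N$ for some $t\in\mathrm{GL}_n(\mathbb{Q})$,
\item $M$ and $N$ are quasi-isomorphic if and only if $qtM\subseteq N$ and $qt^{-1}N\subseteq M$ for some $t\in\mathrm{GL}_n(\mathbb{Q})$ and some integer $q\geq 1$.
\end{itemize}
The second description uses the fact that $M/qM$ is finite for every $M\in R(n)$ and $q\geq 1$. In particular, $\isof$ and $\qisof$ are Borel equivalence relations on $R$.

\begin{defn}
The \textit{$k$-th truncation} of $M\in R(n)$ is the subgroup
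\begin{equation*}
\tau_k(M):=M\cap\tfrac{1}{k!}\mathbb{Z}^n.
\end{equation*}
\end{defn}

Each truncation is a \textit{lattice} in $\mathbb{Q}^n$, i.e.\ a finitely generated subgroup of rank $n$, and there are only countably many lattices. Truncation does not commute with the action of $\mathrm{GL}_n(\mathbb{Q})$. However, the failure is bounded independently of $k$.

\begin{lem}\label{sandwich}
Suppose that $t\in\mathrm{GL}_n(\mathbb{Q})$, and that $q\geq 1$ is an integer such that $qt$ and $qt^{-1}$ have integer entries. Suppose that $M,N\in R(n)$ satisfy $qtM\subseteq N$ and $qt^{-1}N\subseteq M$. Then, for every $k$,
\begin{equation*}
qt\,\tau_k(M)\subseteq\tau_k(N)\subseteq q^{-1}t\,\tau_k(M).
\end{equation*}
In particular, given $t$, $q$, and $\tau_k(M)$, there are at most $q^{2n^2}$ possibilities for $\tau_k(N)$.
\end{lem}

\begin{proof}
The matrix $qt$ maps $M$ into $N$ and maps $\frac{1}{k!}\mathbb{Z}^n$ into itself, which gives the first inclusion. In the same way, $qt^{-1}\tau_k(N)\subseteq\tau_k(M)$, which gives the second. The quotient of the two outer lattices is isomorphic to $(\mathbb{Z}/q^2\mathbb{Z})^n$. Every subgroup of this group is generated by $n$ elements, and so there are at most $q^{2n^2}$ subgroups.
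\end{proof}

\begin{prop}\label{grouptower}
The relations $\isof$ and $\qisof$ have bounded towers.
\end{prop}

\begin{proof}
By Lemma \ref{towerbasic}, it suffices to consider $\qisof$. We regard $\tau_k$ as a Borel map from $R$ to the countable set of lattices in the spaces $\mathbb{Q}^n$, for $n\geq 1$. Since $\tau_k(M)=\tau_{k+1}(M)\cap\frac{1}{k!}\mathbb{Z}^n$ and $M=\bigcup_k\tau_k(M)$, Conditions (\ref{tower1}) and (\ref{tower2}) of Definition \ref{towerdefn} hold.

Let $T_d(n)$ be the finite set of $t\in\mathrm{GL}_n(\mathbb{Q})$ such that all entries of $t$ and $t^{-1}$ have the form $a/b$, for integers with $|a|\leq d$ and $1\leq b\leq d$. Let $F_d$ consist of the pairs $(M,N)\in R(n)\times R(n)$, with $n\leq d$, such that
\begin{equation*}
d!\,tM\subseteq N\quad\text{and}\quad d!\,t^{-1}N\subseteq M\quad\text{for some }t\in T_d(n).
\end{equation*}
These relations are Borel, symmetric, and increasing in $d$, and their union is $\qisof$. By Lemma \ref{sandwich} with $q=d!$, Condition (\ref{tower3}) holds with
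\begin{equation*}
L_d:=(d!)^{2d^2}\max_{n\leq d}|T_d(n)|.\qedhere
\end{equation*}
\end{proof}

\subsection{Invariants of Bernoulli Shifts}\label{consequences}

Combining Proposition \ref{grouptower} with Theorem \ref{solidtheorem}, we obtain the extension of Theorem \ref{citheorem} to all finite ranks.

\begin{cor}\label{solidgroups}
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a Bernoulli factor and that $\Rel$ is a subrelation on $X$. Then, $X$ has a countable partition into $\Rel$-invariant Borel sets $X_0,X_1,\dots$ such that $\Rel|_{X_0}$ is $\mu$-hyperfinite and, for each $i\geq 1$, $\Rel|_{X_i}$ is both $\isof$-ergodic and $\qisof$-ergodic.
\end{cor}

\begin{cor}\label{rankonecor}
Suppose that $\Gamma\curvearrowright(X,\mu)$ is a Bernoulli factor, that $\mu$ has no atoms, and that $\Rel$ is a subrelation on $X$. The following conditions are equivalent.
\begin{enumerate}
\item\label{equiv1} $\Rel$ is $\mu$-hyperfinite,
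\item\label{equiv2} On a conull Borel set, $\Rel$ is reducible to $\cong_1$,
\item\label{equiv3} On a conull Borel set, $\Rel$ is reducible to $\isof$,
\item\label{equiv4} On a conull Borel set, $\Rel$ has a countable-to-one homomorphism to $\qisof$.
\end{enumerate}
\end{cor}

\begin{proof}
Condition (\ref{equiv1}) implies (\ref{equiv2}) by Proposition \ref{standardfacts}(\ref{factrankone}), and (\ref{equiv2}) implies (\ref{equiv3}) since $\cong_1$ is a restriction of $\isof$. A reduction of $\Rel$ is countable-to-one because the classes of $\Rel$ are countable, and so (\ref{equiv3}) implies (\ref{equiv4}). Finally, countable sets are null, and so (\ref{equiv4}) implies (\ref{equiv1}) by Propositions \ref{nullfibres} and \ref{grouptower}.
\end{proof}

We call a Bernoulli shift \textit{non-trivial} if its base measure is not a point mass. When $\Gamma$ is infinite, such a shift is ergodic and essentially free, and its measure has no atoms.

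\begin{cor}\label{amenablecor}
Suppose that $\Gamma$ is infinite and that $\Gamma\curvearrowright(X,\mu)$ is a non-trivial Bernoulli shift. The following conditions are equivalent.
\begin{enumerate}
\item $\Gamma$ is non-amenable,
\item $E_\Gamma$ is $\isof$-ergodic,
\item $E_\Gamma$ is $\qisof$-ergodic.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Corollary \ref{solidgroups} to $E_\Gamma$. By ergodicity, one of the sets $X_i$ is conull. If $\Gamma$ is non-amenable, then this set is not $X_0$, by Proposition \ref{standardfacts}(\ref{factamenable}), and so the second and third conditions hold.

If $\Gamma$ is amenable, then Proposition \ref{standardfacts} gives a reduction to $\cong_1$ on an invariant conull Borel set. Extending it by a constant, we obtain a homomorphism to both $\isof$ and $\qisof$ which is countable-to-one on a conull set. The classes of these relations are countable by Lemma \ref{towerbasic}, and so each class has null preimage. Hence, the second and third conditions fail.
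\end{proof}

\begin{cor}\label{treeablecor}
There is no countable-to-one homomorphism from $\ET$ to $\isof$ or to $\qisof$. In particular, $\ET$ is reducible to neither of these relations, and $\ET$ and $\cong_n$ are incomparable under Borel reducibility for every $n\geq 2$.
\end{cor}

\begin{proof}
The free part of $\{0,1\}^{\mathbb{F}_2}$ is conull for the uniform product measure $\mu$, and a homomorphism to $\isof$ is also a homomorphism to $\qisof$. By Corollary \ref{rankonecor}, a countable-to-one homomorphism would therefore make this Bernoulli shift $\mu$-hyperfinite. Since $\mathbb{F}_2$ is non-amenable, this contradicts Proposition \ref{standardfacts}(\ref{factamenable}). Any reduction of $\ET$ is countable-to-one, and the incomparability now follows from Proposition \ref{standardfacts}(\ref{facttreeable}).
\end{proof}

\begin{remark}
The restriction to finite rank is necessary, since isomorphism of countable torsion-free abelian groups is Borel complete by a theorem of Paolini and Shelah \cite{ps}. Moreover, the Bernoulli hypothesis cannot be weakened to the existence of a spectral gap. The action of $\mathrm{SL}_2(\mathbb{Z})$ on the projective line over $\mathbb{Q}_p$ has a spectral gap, and yet its orbit relation has an injective homomorphism to $\cong_2$, see \cite{ht,ioana}.
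\end{remark}

\appendix

\section{Relative Entropy}

Suppose that $P$ and $Q$ are probability measures on a finite set, with $P$ absolutely continuous with respect to $Q$. Their \textit{relative entropy} is $D(P\|Q):=\sum_xP(x)\log(P(x)/Q(x))$. We write $\Delta(a,b)$ for its value when $P$ and $Q$ are the laws on $\{-1,1\}$ with means $a$ and $b$.

\begin{lem}\label{entropyfacts}
\begin{enumerate}
\item Suppose that $P$ and $Q$ are laws on $\{-1,1\}^m$ as above. Let $a_i(x)$ and $b_i(x)$ be the conditional means of the $i$-th coordinate, under $P$ and $Q$ respectively, given that the earlier coordinates are $x_1,\dots,x_{i-1}$. Then,
\begin{equation*}
D(P\|Q)=\sum_{x\,:\,P(x)>0}P(x)\sum_{i=1}^m\Delta\big(a_i(x),b_i(x)\big),
\end{equation*}
\item $\Delta(a,b)\geq(a-b)^2/2$,
\item $\Delta(a,0)\leq a^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two statements are the chain rule and Pinsker's inequality \cite[Theorem 2.5.3 and Lemma 11.6.1]{ct}. For the third, the inequality $\log(1+t)\leq t$ gives
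\begin{equation*}
\Delta(a,0)=\frac{1+a}{2}\log(1+a)+\frac{1-a}{2}\log(1-a)\leq\frac{(1+a)a-(1-a)a}{2}=a^2.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{sumlemma}
Suppose that $L\geq 1$, that $m\leq L$, and that $t_1,\dots,t_m$ are positive numbers with sum at most $p$. Then, $\sum_jt_j\log(p/t_j)\leq p(1+\log L)$.
\end{lem}

\begin{proof}
We have $\log(p/t_j)=\log L+\log(p/(Lt_j))\leq\log L+p/(Lt_j)$. The result follows on multiplying by $t_j$ and summing.
\end{proof}

\end{document}
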